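\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
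\newcommand{\at}{\operatorname{at}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\hG}{\hat G}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\begin{document}
\title[Weight-monodromy for generic representations]{Weight-monodromy for generic representations in the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the monodromy operator on the cohomology of a Shimura variety of Hodge type with Iwahori level at an odd prime $p$ where the group is unramified. For Hecke eigensystems which occur only in the interior cohomology of middle degree, we prove the weight-monodromy conjecture on every constituent which is generic and tempered at $p$. If the constituent is square-integrable at $p$, we also show that Frobenius is semisimple. The proof is uniform in the group and uses no trace formula. When the Galois image is large, purity extends to the whole eigensystem at arbitrary level.
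\end{abstract}
\maketitle

\section{Introduction}

Let $(\mathsf G,\mathsf X)$ be a Shimura datum of Hodge type with reflex field $\mathsf E$, and let $d$ be the dimension of $\mathsf X$. Let $p>2$ be a prime such that $G=\mathsf G_{\mathbb Q_p}$ is unramified, and let $v$ be a place of $\mathsf E$ above $p$ with residue field of cardinality $q=p^m$. We fix a prime $\ell\neq p$ and identify $\Lambda=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $I\subset G(\mathbb Q_p)$ be an Iwahori subgroup and let $K=K^pI$ be neat. By $H^i_c$ and $H^i$ we denote the \'etale cohomology of the Shimura variety $\Sh_{K,\overline{\mathsf E}}$ with coefficients in $\Lambda$, with and without compact support. The image $H^i_!$ of $H^i_c$ in $H^i$ is a semisimple Hecke module, so that
$$H^i_!=\bigoplus_\Pi \Pi^K\otimes\rho^i(\Pi).$$
Here $\Pi$ runs through irreducible representations of $\mathsf G(\mathbb A_f)$, and $\rho^i(\Pi)$ is a representation of $\Gal(\overline{\mathsf E}/\mathsf E)$ which does not depend on the level.

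Let $\rho$ be one of these representations. The eigenvalues on $\rho$ of a geometric Frobenius element at $v$ are Weil numbers (\cite{RZ82}, \cite{dJ}). Let $\rho_j$ be the sum of the generalised eigenspaces of weight $j$, and let $N$ be the monodromy operator at $v$. One calls $\rho$ \emph{pure of weight $i$ at $v$} if
$$N^k:\rho_{i+k}\longrightarrow\rho_{i-k}$$
is bijective for all $k\geq0$. Deligne's weight-monodromy conjecture \cite{De70} predicts that $\rho^i(\Pi)$ has this property.

For Shimura varieties the question goes back to Rapoport and Zink \cite{RZ82}, who settled the case of semistable surfaces. Counting points at a prime of bad reduction only gives the semisimple local zeta function, and purity is what is needed to recover the true one (see \cite{Ra}). The conjecture is known for varieties uniformised by Drinfeld's space (\cite{It}, \cite{dS}), for complete intersections in toric varieties \cite{Sc} and for hyper-K\"ahler varieties \cite{IZ}. For certain unitary Shimura varieties, purity is proved by Taylor and Yoshida \cite{TY}, Boyer \cite{Bo} and Caraiani \cite{Ca}. These three proofs depend on the special geometry of signature $(1,n-1)$.

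Further cases can be reduced to these by automorphic methods. One has to identify $\rho^i(\Pi)$ by the trace formula, as in \cite{KS1} and \cite{KS2}, and to transfer $\Pi$ to a regular algebraic representation of a general linear group. The weighted fundamental lemma needed for such transfers is the subject of \cite{HD}. This approach treats one family of groups at a time. For groups of type $D$ and constant coefficients the transfer is not regular, so that \cite{Ca} does not apply to it.

A more geometric approach starts from the moduli spaces of $p$-divisible groups of \cite{RZ96}, which uniformise the isogeny classes in the special fibre. Viehmann \cite{Vi} determined their components and dimension, and found that for a simple isocrystal their cohomology is pure. Mantovan's formula \cite{Ma} describes the contribution of these local spaces to the cohomology of a Shimura variety, one Newton stratum at a time. The monodromy operator also depends on the way in which the strata are glued. This information is retained in a formula of Yang and Zhu \cite{YZ}, which rests on the Igusa stacks of \cite{DHKZ1} and on Zhu's categorical local Langlands correspondence \cite{Zh}. The aim of this paper is to deduce purity from that formula.

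Two hypotheses on $\Pi$ enter our results. Let $\mathbb T$ be the spherical Hecke algebra away from a sufficiently large finite set of primes containing $p$ and $\ell$, and let $\fm\subset\mathbb T$ be the maximal ideal defined by $\Pi$. We call $\Pi$ \emph{concentrated} if $(H^i_c)_\fm=0$ for $i\neq d$ and $(H^d_c)_\fm\to (H^d)_\fm$ is injective. If $\Sh_K$ is proper, this holds as soon as $\fm$ is generic in the sense of \cite{YZ}, Def.~1.1 at one odd prime (\cite{YZ}, Thm.~1.5). We call $\Pi_p$ \emph{generic} if its restriction to some hyperspecial subgroup contains the inflation of the Steinberg representation of the reductive quotient. This is the Iwahori-spherical form of the existence of a Whittaker model, compare \cite{BM}.

\begin{theoA}
Let $\Pi$ be concentrated, and let $\Pi_p$ be generic and tempered. Then $\rho^d(\Pi)$ is pure of weight $d$ at $v$.
\end{theoA}

Arthur's conjectures predict that a generic $\Pi_p$ is always tempered. Thus on these constituents the weight-monodromy conjecture follows from the Ramanujan conjecture at the single prime $p$. There is no restriction on the type of $\mathsf G$ or on the signature. In particular, the theorem covers spin groups and all groups of type $D$ which occur in Shimura data of Hodge type.

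Our method also gives information which traces cannot detect.

\begin{theoB}
Let $\Pi$ be concentrated, and let $\Pi_p$ be generic and square-integrable modulo the centre. Then the Frobenius elements at $v$ act semisimply on $\rho^d(\Pi)$.
\end{theoB}

Let $V$ be the minuscule representation of the dual group $\hG$ attached to $\mathsf X$. We say that $\Pi$ has \emph{large image} if a maximal torus of the Zariski closure of the Galois image has $\dim V$ distinct weights on $\rho^d(\Pi)$. By the Eichler--Shimura relation this is the largest possible number.

\begin{theoC}
Let $\Pi$ be as in Theorem A and assume that it has large image. Let $\Pi'$ be an irreducible representation of $\mathsf G(\mathbb A_f)$, of arbitrary level, which is isomorphic to $\Pi$ at almost all primes. Then $\rho^i(\Pi')$ is pure of weight $i$ at $v$ for all $i$.
\end{theoC}

The idea of the proof is the following. Purity holds if and only if the weight operator is a commutator $[N,f]$. The Bernstein centre is the ring of invariant functions of a Frobenius element in the $L$-group, and the weight operator is the gradient $\nabla u$ of a suitable such function $u$. We show that $\nabla u$ is a commutator with $N$ whenever $u$ annihilates all self-extensions of the generic representation $\Pi_p$ (Theorem \ref{thmgrad}). The operator $f$ is obtained by differentiating a null-homotopy on the space of Langlands parameters. The Plancherel theorem shows that the condition on $u$ is satisfied if $\Pi_p$ is tempered (Theorem \ref{thmrigid}).

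That a degeneration of the monodromy forces extensions between Hecke modules is the idea behind Mazur's principle \cite{Ri}. In the cohomology of Drinfeld's space, monodromy and extensions were related by Dat \cite{Da}. The differentiation of homotopies is familiar from the homological algebra of complete intersections, compare \cite{Ei}. Theorem C is deduced from the Eichler--Shimura relation by an argument with algebraic monodromy groups, in the spirit of \cite{Ne} and \cite{IZ}.

We do not obtain the full conjecture. Constituents which are not generic or not tempered at $p$ are only reached through Theorem C, and we do not treat eigensystems which occur in several degrees. The results which we use from the preprints \cite{Zh} and \cite{YZ} in the proofs are Theorems \ref{thmzhu} and \ref{thmyz} below.

\tableofcontents

\section{Review of methods}

\subsection{Monodromy operators}
Let $\sigma$ be a finite-dimensional vector space over $\Lambda=\mathbb C$. Let $w,N\in\End(\sigma)$, where $w$ is semisimple with real eigenvalues and $[w,N]=-2N$. Denote the eigenspaces of $w$ by $\sigma_k$. We call $(\sigma,w,N)$ \emph{balanced} if the eigenvalues are integers and $N^k:\sigma_k\to\sigma_{-k}$ is bijective for all $k\geq0$. Equivalently, $w$ and $N$ are the neutral and the lowering element of an action of $\mathfrak{sl}_2$.

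\begin{lemma}\label{lembal}
\begin{enumerate}
\item $(\sigma,w,N)$ is balanced if and only if $w\in[N,\End(\sigma)]$.
\item Let $\sigma$ be balanced. If $y\in[N,\End(\sigma)]$ commutes with $w$ and $N$, then $y=0$.
\item Let $\tau\subseteq\sigma$ be stable under $w$ and $N$. If $\tau$ and $\sigma/\tau$ are balanced, then so is $\sigma$. If $\sigma$ is balanced and $\tr(w|\tau)=0$, then $\tau$ and $\sigma/\tau$ are balanced.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The condition is necessary, as one sees from the action of $\mathfrak{sl}_2$. Conversely let $w=[N,f]$. The graded $\Lambda[N]$-module $\sigma$ is a direct sum of cyclic modules with homogeneous generators. The projection $\pi$ onto one of them commutes with $N$, hence $\tr(\pi w)=\tr([N,\pi f])=0$. The eigenvalues of $w$ on this summand are of the form $a,a-2,\dotsc,a-2k$. Their sum is zero, so $a=k$.

(ii) In the $\mathfrak{sl}_2$-module $\End(\sigma)$, the vector $y$ has weight zero and is killed by $N$. It therefore lies in the trivial isotypic component. This component meets the image of $N$ only in $0$.

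(iii) The first assertion follows from the five lemma. For the second, $N^k:\tau_k\to\tau_{-k}$ is injective, and $\sum_{k>0}k(\dim\tau_k-\dim\tau_{-k})=0$. So these maps are bijective, and then the same holds for $\sigma/\tau$.
\end{proof}

\subsection{Tempered modules}\label{sechecke}
We fix a hyperspecial subgroup $K_p\supseteq I$, and a pinning of $G$ which gives rise to $K_p$ and $I$. Let $H$ be the Hecke algebra of $(G(\mathbb Q_p),I)$ over $\Lambda$. Let $e\in H$ be the idempotent of the sign character of the Hecke algebra of $(K_p,I)$, and set
$$P=He.$$
An irreducible representation $\pi$ contains the Steinberg representation of $K_p$ if and only if $\Hom_H(P,\pi^I)\neq0$. The algebra $H$ is noetherian and of finite global dimension (see \cite{OS1}). Thus every finitely generated module defines an object of $\Perf(H)$, the homotopy category of bounded complexes of finitely generated projective modules.

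Let ${}^LG=\hG\rtimes\langle\phi\rangle$, where $\phi$ is the geometric Frobenius of a finite unramified extension of $\mathsf E_v$ which splits $G$, taken over $\mathbb Q_p$. We use Bernstein's isomorphism to identify the centre of $H$ with
$$R=\Lambda[\hG\phi]^{\hG}.$$
The closed points of $\Spec R$ are the $\hG$-conjugacy classes of semisimple elements $s\in\hG\phi$. Each such element has a unique polar decomposition
\begin{equation}\label{glpolar}
s=s_c\,p^{h/2}.
\end{equation}
Here $s_c$ generates a relatively compact subgroup, and $h\in\hg=\Lie\hG$ is fixed by $s_c$ and is semisimple with real eigenvalues in every representation of $\hG$.

Let $\Theta\subset(\Spec R)(\mathbb C)$ be the set of central characters of the simple tempered $H$-modules. We need three facts about these modules.

\begin{enumerate}
\item[(T1)] If $s$ represents a point of $\Theta$, then $h$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\hg$ (possibly zero) which is fixed by $s_c$. If the module is square-integrable modulo the centre, then the common centraliser of $s_c$ and this triple in $\hg$ is central.
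\item[(T2)] Let $\mathcal C\supset H$ be the Schwartz algebra. Every finite-dimensional $H$-module whose simple subquotients are tempered extends to a $\mathcal C$-module.
\item[(T3)] The inclusion $R\to\mathcal C$ extends to a homomorphism from the ring of smooth functions on $(\Spec R)(\mathbb C)$ to the centre of $\mathcal C$. A function which vanishes on $\Theta$ is mapped to zero.
\end{enumerate}
In (T3), a function is called smooth if it extends locally to a smooth function on an ambient affine space. Statement (T1) says that tempered representations have bounded Langlands parameters, and square-integrable ones discrete parameters. See \cite{KL} for split groups with connected centre and \cite{So} in general. Statement (T2) is Casselman's criterion (\cite{Op}, Lemma 2.20), and (T3) follows from the Plancherel isomorphism (\cite{DO}, Thm.~5.3 and Cor.~5.5).

\subsection{The stack of parameters}
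Let
$$Z=\{(g,N)\in\hG\phi\times\hg\mid \Ad(g)N=p^{-1}N\},\qquad \cX=[Z/\hG].$$
Then $\cX$ is the stack of Langlands parameters over $\Lambda$ which are unipotent on inertia. The affine scheme $Z$ has dimension $\dim\hG$, so its equations exhibit it as a complete intersection (see \cite{DHKM}). Let $\Coh(\cX)$ be the bounded derived category of coherent sheaves. As $\hG$ is linearly reductive, the morphisms in $\Coh(\cX)$ are the $\hG$-invariant morphisms in $\Coh(Z)$.

Let $\cS\in\Coh(\cX)$ be the unipotent coherent Springer sheaf. We do not need its definition, but only the following properties.

\begin{theorem}[\cite{Zh}]\label{thmzhu}
There is a $\Lambda$-linear exact functor $L:\Perf(H)\to\Coh(\cX)$ with $L(H)=\cS$ and $L(P)\cong\cO_\cX$. For $u\in R$ it maps the endomorphism $u$ of $H$ to multiplication by the function $u(g)$.
\end{theorem}

This is the restriction of the categorical local Langlands correspondence to the Iwahori block of $G(\mathbb Q_p)$. The isomorphism $L(P)\cong\cO_\cX$ is its Whittaker normalisation. For split groups compare also \cite{BCHN} and \cite{He}.

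The representation $V$ extends to a representation $r$ of $\hG\rtimes\langle\phi^m\rangle$. Let $\cV$ be the associated vector bundle on $\cX$. It has a tautological action of the Weil group $W_{\mathsf E_v}$, in which a geometric Frobenius element acts by $r(g^m)$ and the monodromy operator is $r(N)$.

\begin{theorem}[\cite{YZ}, Thm.~1.10]\label{thmyz}
There is an ind-coherent complex $\mathfrak I$ on $\cX$ with an action of the prime-to-$p$ Hecke algebra, together with isomorphisms
$$\Hom(\cV\otimes\cS,\mathfrak I[i])\cong H^{d+i}_c(d/2)$$
which are equivariant for this algebra, for $H$ and for $W_{\mathsf E_v}$. On the left, $H$ acts through $\cS$ and $W_{\mathsf E_v}$ acts through $\cV$.
\end{theorem}

\begin{remark}
Other conventions replace $V$ by its dual, or an $H$-module by its contragredient. This does not affect our arguments. They apply to every $V$, and our hypotheses on $\Pi_p$ are stable under passage to the contragredient. We use no property of $\mathfrak I$ beyond those stated.
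\end{remark}

\section{Self-extensions of tempered modules}

In this section we fix a simple tempered $H$-module $E$. Let $\fa\subset R$ be its central character, represented by a semisimple element $s=s_cp^{h/2}$. We construct elements of $\fa$ which annihilate the self-extensions of $E$ and have prescribed gradients.

\subsection{Gradients}\label{secslice}
We choose a non-degenerate ${}^LG$-invariant symmetric bilinear form $(\ ,\ )$ on $\hg$. For a representation $U$ of $\hG$ let
$$\Cov(U)=(\Lambda[\hG\phi]\otimes U)^{\hG}$$
be the $R$-module of equivariant maps $\hG\phi\to U$. The gradient $\nabla u\in\Cov(\hg)$ of $u\in R$ is defined by
$$(\nabla u(g),\xi)=\frac{d}{dt}\Big|_{t=0}u(\exp(t\xi)g).$$
Since $u$ is invariant, $\nabla u(g)$ is orthogonal to $(1-\Ad g)\hg$, and hence fixed by $\Ad g$.

Let $C$ be the centraliser of $s$ in $\hG$ and let $\fc$ be its Lie algebra. We have an orthogonal decomposition $\hg=\fc\oplus(1-\Ad s)\hg$. By the uniqueness of (\ref{glpolar}), $h$ lies in $\fc$ and is fixed by $C$. The conjugacy class of $s$ is closed, and $C^0s$ is a slice to it. Let $\Lambda[[\fc]]$ be the ring of formal functions on $\fc$ at $0$. By Luna's slice theorem \cite{Lu}, the substitution $g=\exp(x)s$ induces isomorphisms
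\begin{equation}\label{glluna}
\hat R\cong\Lambda[[\fc]]^C,\qquad \Cov(U)\otimes_R\hat R\cong(\Lambda[[\fc]]\otimes U)^C,
\end{equation}
where $\hat R$ is the $\fa$-adic completion. The same substitution identifies an analytic neighbourhood of $0$ in $\fc/\!/C$ with one of $\fa$ in $(\Spec R)(\mathbb C)$.

\begin{lemma}\label{lemgrad}
Let $u\in R$ and $u_0\in\Lambda[\fc]^C$ with $u\equiv u_0$ modulo $\fa^2\hat R$. Then under (\ref{glluna}), $\nabla u$ is congruent modulo $\fa$ to the gradient of the polynomial $u_0$ on $\fc$.
\end{lemma}
\begin{proof}
Let $\gamma=\nabla u(\exp(x)s)$. It is fixed by $\Ad(\exp(x)s)$. Over $\Lambda[[\fc]]$ the operator $\Ad(\exp(x)s)-1$ is invertible on $(1-\Ad s)\hg$, and on $\fc$ it is the product of $\ad x$ and an invertible operator. Hence $\gamma$ takes values in $\fc$ and $[x,\gamma]=0$. The derivative of $u(\exp(x)s)$ in the direction $\xi\in\fc$ is therefore
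$$\Big(\gamma,\frac{e^{\ad x}-1}{\ad x}\,\xi\Big)=(\gamma,\xi).$$
Thus $\gamma$ is the gradient of the image of $u$ in $\Lambda[[\fc]]^C$. By the Leibniz rule, the gradient of an element of $\fa^2\hat R$ lies in $\fa\cdot(\Lambda[[\fc]]\otimes\fc)^C$.
\end{proof}

\subsection{Two invariant functions}
As $R/\fa^2=\hat R/\fa^2\hat R$, we can choose $u_1,u_2\in\fa$ with
\begin{equation}\label{glu}
u_1\equiv(h,x),\qquad u_2\equiv\tfrac12(x,x)\pmod{\fa^2\hat R}.
\end{equation}
By Lemma \ref{lemgrad} they satisfy
\begin{equation}\label{glgradu}
\nabla u_1\equiv h,\qquad\nabla u_2\equiv x\pmod{\fa}.
\end{equation}

\begin{theorem}\label{thmrigid}
Let $0\to E\to\tilde E\to E\to0$ be an exact sequence of $H$-modules.
\begin{enumerate}
\item $u_1$ annihilates $\tilde E$.
\item If $E$ is square-integrable modulo the centre, then $u_2$ annihilates $\tilde E$.
\end{enumerate}
\end{theorem}

The proof rests on two lemmas. The use of the Schwartz algebra to control extensions follows \cite{OS2}.

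\begin{lemma}\label{lemschwartz}
Let $u\in\fa$. Assume that $u\equiv u_0$ modulo $\fa^2\hat R$, where $u_0$ is a holomorphic function on a neighbourhood of $\fa$ which vanishes at the points of $\Theta$ in this neighbourhood. Then $u\tilde E=0$.
\end{lemma}
\begin{proof}
Let $a_1,\dotsc,a_k$ generate $\fa^2$. The ring $\hat R$ is faithfully flat over the analytic local ring at $\fa$. Near $\fa$ we thus have $u=u_0+\sum\psi_ia_i$ with holomorphic functions $\psi_i$. Away from $\fa$ we have
$$u=\sum_i\frac{u\,\overline{a_i}}{\sum_j|a_j|^2}\,a_i.$$
A partition of unity gives smooth functions $\chi_i$ such that $u-\sum\chi_ia_i$ vanishes on $\Theta$. By (T3) this implies $u\in\mathcal C\fa^2$. Now $\tilde E$ is a $\mathcal C$-module by (T2), and $\fa^2\tilde E=0$ because $\fa E=0$.
\end{proof}

Let $\mathfrak t$ be a Cartan subalgebra of $\fc$. It contains $h$. Every point of $(\Spec R)(\mathbb C)$ close to $\fa$ is represented by $\exp(x)s$ with $x\in\mathfrak t$ close to $0$.

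\begin{lemma}\label{lemtheta}
Let $x\in\mathfrak t$ be sufficiently small, and assume that $\exp(x)s$ represents a point of $\Theta$. Then $(h,x)=0$. If $E$ is square-integrable modulo the centre, then $x$ is central in $\hg$.
\end{lemma}
\begin{proof}
Write $x=x_c+x_r$ with $x_c,x_r\in\mathfrak t$, where $x_c$ has imaginary and $x_r$ has real eigenvalues. The polar decomposition of $\exp(x)s$ is given by $\exp(x_c)s_c$ and $h'=h+2x_r/\log p$. By (T1), $h'$ is the neutral element of a triple $(e_+,h',e_-)$ fixed by $\exp(x_c)s_c$. Neutral elements form finitely many conjugacy classes, and each class meets $\mathfrak t$ in a finite set. For small $x$ we conclude that $h'=h$ and $x=x_c$.

The operators $\Ad s_c$ and $\ad x$ are semisimple and commute. For small $x$, a vector fixed by $\exp(x)s_c$ is therefore fixed by $s_c$ and killed by $\ad x$. Applying this to $e_\pm$ we obtain
$$(h,x)=([e_+,e_-],x)=(e_+,[e_-,x])=0.$$
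By Malcev's theorem, all triples in the reductive Lie algebra $\hg^{s_c}$ with neutral element $h$ are conjugate under its adjoint group. If $E$ is square-integrable modulo the centre, (T1) thus shows that the common centraliser of $s_c$ and $(e_+,h,e_-)$ is central in $\hg$. This centraliser contains $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmrigid}]
For (i) we apply Lemma \ref{lemschwartz} with $u_0=(h,x)$. For (ii) write $x=x'+z$, where $x'\in[\hg,\hg]$ and $z$ is central. The coordinates of $z$ are $C$-invariant linear functions on $\fc$, so $(z,z)\in\fa^2\hat R$. Hence we may take $u_0=\frac12(x',x')$. In both cases $u_0$ vanishes on $\Theta$ near $\fa$ by Lemma \ref{lemtheta}.
\end{proof}

\section{Gradients and monodromy}

\subsection{The local theorem}
Let $F$ be a contravariant $\Lambda$-linear cohomological functor from $\Coh(\cX)$ to vector spaces. Then
$$M=F(\cV\otimes\cS)$$
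is an $H$-module. We assume that
\begin{equation}\label{glhyp}
\begin{gathered}
F(\cV\otimes\cS[i])=0\text{ for }i\neq0,\\
M\text{ is finite-dimensional and semisimple.}
\end{gathered}
\end{equation}
Let $E$ be a simple $H$-module, which in this section need not be tempered, and let
$$\sigma=\Hom_H(E,M).$$
An endomorphism $A$ of $\cV$ induces an $H$-linear endomorphism of $M$, and hence an endomorphism $A^*$ of $\sigma$. This applies to $r(N)$ and to the elements of $\Cov(\End V)$. To simplify the notation we write $N^*$ and $(\nabla u)^*$ for $r(N)^*$ and $r(\nabla u)^*$.

\begin{theorem}\label{thmgrad}
Assume that $\Hom_H(P,E)\neq0$. Let $u\in R$ annihilate every extension of $E$ by $E$. Then
$$(\nabla u)^*\in[N^*,\End(\sigma)].$$
\end{theorem}

We first construct a non-zero morphism $c:J\to E$ in $\Perf(H)$. Then we show that the product of $L(c)$ and $\nabla u$ is a commutator with $N$. Finally we use (\ref{glhyp}) to cancel $c$.

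\subsection{The morphism $c$}
Let $Q$ be the cone of multiplication by $u$ on $P$. We have a distinguished triangle
$$P\xrightarrow{\ u\ }P\xrightarrow{\ j\ }Q\xrightarrow{\ \delta\ }P[1],$$
and we set $\varepsilon=j[1]\circ\delta:Q\to Q[1]$. Choose a non-zero map $b:P\to E$. The assumption on $u$, applied to the split extension, gives $uE=0$. So there is a morphism $\beta:Q\to E$ with $\beta j=b$. It is unique because $\Hom(P[1],E)=0$. We complete it to a distinguished triangle
$$J[1]\xrightarrow{\ \alpha\ }Q\xrightarrow{\ \beta\ }E\longrightarrow J[2]$$
and define $c:J\to E$ by
\begin{equation}\label{glc}
c[1]=\beta[1]\circ\varepsilon\circ\alpha.
\end{equation}

\begin{lemma}\label{lemc}
$c\neq0$.
\end{lemma}
\begin{proof}
If $c=0$, then $\beta[1]\varepsilon=\theta\beta$ for some $\theta:E\to E[1]$. Let $\tilde E$ be the self-extension with class $\theta$. As $P$ is projective, $b$ lifts to a map $P\to\tilde E$. As $u\tilde E=0$, this lift extends to $Q$. The uniqueness of $\beta$ shows that $\beta$ factors through $\tilde E\to E$, and hence $\theta\beta=0$. We obtain $b[1]\delta=\beta[1]\varepsilon=0$. This means that $b=b'u$ for some $b':P\to E$. But $b'u=ub'=0$, a contradiction.
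\end{proof}

\subsection{Differentiation on the space of parameters}
Let $\mathcal J=L(J)$ and $\mathcal E=L(E)$. We use the same letter for a morphism in $\Perf(H)$ and its image under $L$. By Theorem \ref{thmzhu} we may identify $L(Q)$ with the complex $\mathcal Q=[\cO\xrightarrow{u}\cO]$ in degrees $-1$ and $0$, compatibly with $j$ and $\delta$.

\begin{proposition}\label{propat}
There is a morphism $\Xi:\mathcal J\to\mathcal E\otimes\hg$ in $\Coh(\cX)$ with
$$c\otimes\nabla u=(1\otimes\ad N)\circ\Xi.$$
\end{proposition}
\begin{proof}
We first work on $Z$ and ignore the action of $\hG$. Let $\mathbb L$ be the cotangent complex of $Z$. As $Z$ is a complete intersection, $\mathbb L$ has two terms. The term of degree $-1$ is the free module on the space of equations
$$m_\eta=(\eta,\ p\Ad(g)N-N),\qquad\eta\in\hg,$$
and the term of degree $0$ is the restriction of the cotangent bundle of $\hG\phi\times\hg$. At a point of $Z$, the derivative of $m_\eta$ along the curve $(\exp(t\xi)g,N)$ is
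$$(\eta,[\xi,N])=([N,\eta],\xi).$$
Projecting to the cotangent bundle of $\hG\phi$, we thus obtain a morphism
$$\mathbb L\longrightarrow\Omega=\big[\cO\otimes\hg\xrightarrow{\ \ad N\ }\cO\otimes\hg\big].$$
It maps $du:\cO\to\mathbb L$ to the section $\nabla u$ of the term of degree $0$ of $\Omega$.

Every $\mathcal F\in\Coh(Z)$ has an Atiyah class $\at_{\mathcal F}:\mathcal F\to\mathcal F[1]\otimes\mathbb L$. It is natural in $\mathcal F$ and compatible with pullback (\cite{Il}, IV.2.3). The complex $\mathcal Q$ is the pullback under $u:Z\to\mathbb A^1$ of $[\cO\xrightarrow{t}\cO]$. On a smooth scheme, the Atiyah class of a complex of free modules is up to sign the exterior derivative of its differential. Hence
$$\at_{\mathcal Q}=\pm\,\varepsilon\otimes du.$$
By (\ref{glc}) and naturality,
$$\pm\,c[1]\otimes du=(\beta[1]\otimes1)\circ\at_{\mathcal Q}\circ\alpha=\at_{\mathcal E}\circ\beta\circ\alpha=0.$$
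Therefore the composition of $c\otimes\nabla u:\mathcal J\to\mathcal E\otimes\hg$ with $\mathcal E\otimes\hg\to\mathcal E\otimes\Omega$ is zero. The distinguished triangle
$$\mathcal E\otimes\hg\xrightarrow{\ 1\otimes\ad N\ }\mathcal E\otimes\hg\longrightarrow\mathcal E\otimes\Omega\longrightarrow\mathcal E[1]\otimes\hg$$
now provides a solution $\Xi$ in $\Coh(Z)$.

The space $\Hom_Z(\mathcal J,\mathcal E\otimes\hg)$ is a rational representation of $\hG$. Composition with $1\otimes\ad N$ is an equivariant endomorphism of it, and $c\otimes\nabla u$ is invariant. The projection of $\Xi$ to the invariants is thus again a solution, and it is a morphism in $\Coh(\cX)$.
\end{proof}

\begin{example}
Let $G=PGL_2$ and let $E$ be the Steinberg module. A slice of $Z$ at its parameter has coordinates $x$ and $n$, for Frobenius and monodromy, with the single equation $xn=0$. Take $u=x$. Then $\mathcal E=\cO/(x)$, the complex $\mathcal J$ is the ideal $(n)$, and $c$ is the composition $(n)\to\cO\to\cO/(x)$. On the branch $x=0$, the raising operator which completes $N$ to an $\mathfrak{sl}_2$-triple has a simple pole at $n=0$. Multiplication by $c$ removes this pole, and the result is $\Xi$ up to a scalar.
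\end{example}

\subsection{Proof of the local theorem}

\begin{lemma}\label{lemrep}
Let $D$ be a contravariant $\Lambda$-linear cohomological functor on $\Perf(H)$ with $D(H[i])=0$ for $i\neq0$. Then $D(Y)\cong\Hom(Y,D(H))$, where the morphisms are taken in the derived category of $H$-modules. This isomorphism is natural in $Y$ and compatible with the natural endomorphisms of $D$.
\end{lemma}
\begin{proof}
For a finitely generated projective module this is clear. Let $Y$ be a bounded complex of such modules, with stupid truncations $Y^{\geq1}\to Y\to Y^{\leq0}$. By induction on the length, $D$ vanishes on every complex whose term of degree $0$ is zero. The long exact sequences therefore give
\begin{equation}\label{gltrunc}
D(Y)\twoheadleftarrow D(Y^{\leq0})\hookrightarrow D(Y^0).
\end{equation}
In the same way $D(Y^{\leq-1}[-1])$ injects into $D(Y^{-1})$, and $D(Y^1)$ surjects onto $D(Y^{\geq1}[1])$. Hence the image of the injection in (\ref{gltrunc}) is the kernel of $D(Y^0)\to D(Y^{-1})$, and the kernel of the surjection is the image of $D(Y^1)$. Thus $D(Y)$ is the cohomology in degree $0$ of the complex $\Hom_H(Y^\bullet,D(H))$. The maps in (\ref{gltrunc}) commute with chain maps and with natural endomorphisms of $D$, which proves the remaining assertions.
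\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgrad}]
Composing $\Xi$ with $\hg\to\End(V)$ we obtain a morphism $\Xi_V:\cV\otimes\mathcal J\to\cV\otimes\mathcal E$. Proposition \ref{propat} becomes
\begin{equation}\label{glcomm}
r(\nabla u)\otimes c=(r(N)\otimes1)\circ\Xi_V-\Xi_V\circ(r(N)\otimes1).
\end{equation}
We apply Lemma \ref{lemrep} to $D(Y)=F(\cV\otimes L(Y))$. It identifies $F(\cV\otimes\mathcal E)$ with $\sigma$ and $F(\cV\otimes\mathcal J)$ with $\Hom(J,M)$. Under these identifications $F(1\otimes c)$ is composition with $c$, and the endomorphisms of $\cV$ act through $M$.

As $M$ is semisimple, it has a projection onto its isotypic component $E\otimes\sigma$ which commutes with all $H$-linear endomorphisms. By Lemma \ref{lemc} there is a linear form $\lambda$ on $\Hom(J,E)$ with $\lambda(c)=1$. Let $\kappa$ be the composition
$$\Hom(J,M)\longrightarrow\Hom(J,E)\otimes\sigma\xrightarrow{\ \lambda\otimes1\ }\sigma.$$
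It commutes with the action of $\End(\cV)$, and $\kappa\circ F(1\otimes c)$ is the identity of $\sigma$. Let $f=\kappa\circ F(\Xi_V)\in\End(\sigma)$. Applying first $F$ and then $\kappa$ to (\ref{glcomm}), we obtain $(\nabla u)^*=fN^*-N^*f$.
\end{proof}

\section{Purity}

\subsection{Generic constituents}

\begin{proof}[Proof of Theorems A and B]
All Iwahori subgroups of $G(\mathbb Q_p)$ are conjugate. As $\Pi_p$ is generic, we can therefore choose $K_p$ in Section \ref{sechecke} such that $E=\Pi_p^I$ satisfies $\Hom_H(P,E)\neq0$. Let $\fm\subset\mathbb T$ be the maximal ideal of $\Pi$, and set
$$F(\mathcal F)=\Hom(\mathcal F,\mathfrak I)\otimes_{\mathbb T}\mathbb T_\fm.$$
This is a cohomological functor, since localisation is exact. By Theorem \ref{thmyz} we have $F(\cV\otimes\cS[-i])=(H^{d+i}_c)_\fm(d/2)$. As $\Pi$ is concentrated, this vanishes for $i\neq0$, and
$$M=(H^d_c)_\fm(d/2)=(H^d_!)_\fm(d/2)$$
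is a semisimple $H$-module. Thus (\ref{glhyp}) holds. The $W_{\mathsf E_v}$-module $\sigma=\Hom_H(E,M)$ has $\rho^d(\Pi)(d/2)$ as a direct summand, so it is enough to prove the corresponding statements for $\sigma$.

The representation $\Pi$ is unitary, so $E$ is tempered under the hypotheses of either theorem. Let $\fa$, $s=s_cp^{h/2}$ and $\fc$ be as in Section \ref{secslice}. By Theorem \ref{thmzhu}, a function in $R$ acts on $\cV\otimes\cS$ as the corresponding central element of $H$. The action of $\Cov(\End V)$ on $\sigma$ therefore factors through
$$\mathcal A=\Cov(\End V)/\fa=(\Lambda[[\fc]]\otimes\End V)^C/\fa.$$
In this algebra we have
$$r(g^m)=\exp(m\,r(x))\cdot r(s^m),$$
and the two factors commute. The second is a constant semisimple matrix. The first is unipotent by the Cayley--Hamilton theorem, because the non-leading coefficients of the characteristic polynomial of $r(x)$ are invariants which vanish at $0$. So this is the Jordan decomposition. Further, $r(s^m)=r(s_c^m)\,q^{r(h)/2}$, where the factors commute and the eigenvalues of $r(s_c^m)$ have absolute value $1$.

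Since $F$ is contravariant, geometric Frobenius acts on $\sigma$ by the inverse of $r(g^m)^*$, and the monodromy operator is $-N^*$. Let $w$ be the operator which is multiplication by $k$ on the part of $\sigma$ of weight $k$. Let $y$ be the logarithm of the unipotent part of Frobenius. The preceding discussion and (\ref{glgradu}) give
$$w=-r(h)^*=-(\nabla u_1)^*,\qquad y=-m\,r(x)^*=-m\,(\nabla u_2)^*.$$
The commutation relation between Frobenius and monodromy shows that $[w,N^*]=-2N^*$, and that $y$ commutes with $w$ and $N^*$.

By Theorem \ref{thmrigid}(i) and Theorem \ref{thmgrad} we have $w\in[N^*,\End(\sigma)]$. Hence $\sigma$ is balanced by Lemma \ref{lembal}(i). This is Theorem A.

If $E$ is square-integrable modulo the centre, Theorem \ref{thmrigid}(ii) and Theorem \ref{thmgrad} show that $y\in[N^*,\End(\sigma)]$. Thus $y=0$ by Lemma \ref{lembal}(ii). Any other Frobenius element differs from the chosen one by a factor $\exp(tN^*)$, and is therefore conjugate to it in $GL(\sigma)$. This proves Theorem B.
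\end{proof}

\subsection{Application to arbitrary level}

\begin{proof}[Proof of Theorem C]
Let $\rho=\rho^d(\Pi)$ and $\rho'=\rho^i(\Pi')$. We may assume $\rho'\neq0$. Let $n=\dim V$.

Theorem \ref{thmyz} also applies with $p$ replaced by almost any other prime. The characteristic polynomial of the tautological Frobenius on $\cV$ has degree $n$, and its coefficients lie in the Bernstein centre. At almost all primes this centre acts by the same character on $\Pi$ and on $\Pi'$. By the Cayley--Hamilton theorem, almost all Frobenius elements thus have at most $n$ distinct eigenvalues on $\rho\oplus\rho'$. (This is the Eichler--Shimura relation, compare \cite{DHKZ2}.)

Let $\Gamma$ be the Zariski closure of the Galois image in $GL(\rho\oplus\rho')$. Purity is unaffected by a finite extension of the base field, so we may assume that $\Gamma$ is connected. To have at most $n$ distinct eigenvalues is a closed condition. By the Chebotarev density theorem it holds on all of $\Gamma$, so a maximal torus $T\subseteq\Gamma$ has at most $n$ weights on $\rho\oplus\rho'$. By assumption $n$ weights occur on $\rho$. Hence every weight on $\rho'$ also occurs on $\rho$.

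This has two consequences. First, $i=d$, because at almost all places the Frobenius eigenvalues on $\rho$ and $\rho'$ have weights $d$ and $i$, respectively \cite{De80}. Second, the reductive quotient $\overline\Gamma$ of $\Gamma$ acts faithfully on the semisimplification $\rho^{\rm ss}$. Indeed, the kernel is a normal subgroup of a connected reductive group which meets a maximal torus trivially.

Let $N$ be the monodromy operator at $v$ on $\rho\oplus\rho'$, and let $w$ be the operator which acts by $k$ on the part of weight $d+k$. Then $N\in\Lie\Gamma$. The polar decomposition of a Frobenius element at $v$ shows that $w+d\in\Lie\Gamma$, and that of a Frobenius element at a good place shows that the scalar $d$ lies in $\Lie\Gamma$. So $w\in\Lie\Gamma$.

By Theorem A, $(\rho,w,N)$ is balanced. Let $\tau$ be a Galois subquotient of $\rho$. Its determinant is a Hodge--Tate character, and hence comes from an algebraic Hecke character (see \cite{Se}). It therefore has the same weight $d\dim\tau$ at all finite places not above $\ell$, which means that $\tr(w|\tau)=0$. Lemma \ref{lembal}(iii), applied along a composition series, shows that $\rho^{\rm ss}$ is balanced. Thus $w=[N,f]$ on $\rho^{\rm ss}$ for some $f\in\End(\rho^{\rm ss})$.

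As $\overline\Gamma$ is reductive, there is a $\overline\Gamma$-equivariant projection $\End(\rho^{\rm ss})\to\Lie\overline\Gamma$. Applying it, we may assume that $f\in\Lie\overline\Gamma$. The relation $w=[N,f]$ then holds in every representation of $\overline\Gamma$, and in particular on each irreducible subquotient of $\rho'$. By Lemma \ref{lembal}(i) and (iii), $\rho'$ is balanced. In other words, it is pure of weight $d=i$ at $v$.
\end{proof}

\begin{thebibliography}{DHKZ2}

\bibitem[BM]{BM} D. Barbasch, A. Moy, \emph{Whittaker models with an Iwahori fixed vector}, Contemp. Math. 177 (1994).

\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. 235 (2024).

\bibitem[Bo]{Bo} P. Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).

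\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[DHKZ1]{DHKZ1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DHKZ2]{DHKZ2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[Da]{Da} J.-F. Dat, \emph{Espaces sym\'etriques de Drinfeld et correspondance de Langlands locale}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. 27 (2025).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[De1]{De70} P. Deligne, \emph{Th\'eorie de Hodge I}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970).

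\bibitem[De2]{De80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DO]{DO} P. Delorme, E. Opdam, \emph{The Schwartz algebra of an affine Hecke algebra}, J. Reine Angew. Math. 625 (2008).

\bibitem[dS]{dS} E. de Shalit, \emph{The $p$-adic monodromy-weight conjecture for $p$-adically uniformized varieties}, Compos. Math. 141 (2005).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[He]{He} E. Hellmann, \emph{On the derived category of the Iwahori--Hecke algebra}, Compos. Math. 159 (2023).

\bibitem[Il]{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem[IZ]{IZ} K. Ito, H. Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

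\bibitem[It]{It} T. Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem[KS1]{KS1} A. Kret, S. W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023).

\bibitem[KS2]{KS2} A. Kret, S. W. Shin, \emph{Galois representations for even general special orthogonal groups}, arXiv:2010.08408.

\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Ma]{Ma} E. Mantovan, \emph{On the cohomology of certain PEL-type Shimura varieties}, Duke Math. J. 129 (2005).

\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ecole Norm. Sup. 51 (2018).

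\bibitem[Op]{Op} E. Opdam, \emph{On the spectral decomposition of affine Hecke algebras}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[OS1]{OS1} E. Opdam, M. Solleveld, \emph{Homological algebra for affine Hecke algebras}, Adv. Math. 220 (2009).

\bibitem[OS2]{OS2} E. Opdam, M. Solleveld, \emph{Extensions of tempered representations}, Geom. Funct. Anal. 23 (2013).

\bibitem[Ra]{Ra} M. Rapoport, \emph{On the bad reduction of Shimura varieties}, in: Automorphic forms, Shimura varieties, and $L$-functions, Vol. II, Academic Press, 1990.

\bibitem[RZ1]{RZ82} M. Rapoport, Th. Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982).

\bibitem[RZ2]{RZ96} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton, 1996.

\bibitem[Ri]{Ri} K. Ribet, \emph{On modular representations of $\Gal(\overline{\mathbb Q}/\mathbb Q)$ arising from modular forms}, Invent. Math. 100 (1990).

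\bibitem[Sc]{Sc} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Se]{Se} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[So]{So} M. Solleveld, \emph{A local Langlands correspondence for unipotent representations}, Amer. J. Math. 145 (2023).

\bibitem[Vi]{Vi} E. Viehmann, \emph{Moduli spaces of $p$-divisible groups}, J. Algebraic Geom. 17 (2008).

\bibitem[YZ]{YZ} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\bibitem[Zh]{Zh} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}
\end{document}
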